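\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lv}{lv}

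\begin{document}

\title[Rigidity of boundary actions in rank one]
{Rigidity of lattice actions on the boundaries of rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth perturbations of the action of a lattice on the sphere at
infinity of a rank one symmetric space. Our main theorem says that this
action is locally rigid for every lattice if the space has dimension at
least four, and for every cocompact lattice in dimension three. The proof is
a Newton iteration driven by homotopy operators for group cohomology with
coefficients in vector fields. We obtain these operators from a transfer
operator and a vanishing theorem for highest weight modules. We deduce that
the weak stable foliation of a closed rank one locally symmetric manifold of
dimension at least three is smoothly stable.
\end{abstract}

\maketitle
\tableofcontents

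\section{Introduction}

In this paper we prove that lattices of real rank one act rigidly on the
sphere at infinity.

Let $\HH$ be a real, complex, quaternionic or octonionic hyperbolic space and
let $\Gamma$ be a lattice in $\Isom(\HH)$. By theorems of Weil \cite{Weil} and
of Garland and Raghunathan \cite{GR}, every small deformation of $\Gamma$
inside $\Isom(\HH)$ is a conjugation, provided that $\dim\HH\ge3$, and
$\dim\HH\ge4$ when $\Gamma$ is not cocompact. The group $\Isom(\HH)$ acts on
the sphere at infinity $S$, so we may allow $\Gamma$ to move in the much
larger group $\Diff(S)$. The local rigidity problem for boundary actions asks
whether every small deformation is then still a conjugation. We refer to
Fisher's survey \cite{Fisher} for its history.

When the rank is at least two the answer is yes, by the work of Kanai
\cite{Kanai} and of Katok and Spatzier \cite{KS} for cocompact lattices, and
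of Brown, Rodriguez Hertz and Wang \cite{BRW} in general. The last two works
use the dynamics of a higher rank abelian subgroup.

In rank one there is no such subgroup. For a cocompact lattice, hyperbolicity
gives a topological conjugacy \cite{Sullivan}, but does not show that it is
smooth. Moreover, nothing forces a perturbation to preserve the conformal
structure of $S$, or its horizontal distribution. For a lattice with cusps
even the topological conjugacy is unavailable, because parabolic elements are
not structurally stable.

We take a different route, which we learned from the paper of Miranda,
Monnier and Zung on Hamiltonian actions on Poisson manifolds \cite{MMZ}. They
observe that the difference between two nearby momentum maps is a cocycle up
to a quadratic error. Homotopy operators with good estimates, for the complex
of the \emph{unperturbed} action alone, are then enough to run Newton's
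method. No manifold structure on the space of actions is needed. In their
setting the homotopy operators come from the compactness of the group.

Our group is discrete and preserves no measure on $S$, so the operators must
come from somewhere else. We build them in two steps. First we show that the
identity on $1$-cochains is homotopic to a sum of weighted compositions with
contractions. Like the transfer operators of Ruelle \cite{Ruelle}, this sum
has small essential spectrum on $C^k$ for large $k$, and only a
finite-dimensional obstruction survives. Then we prove that the obstruction
$H^1(\Gamma,\Vect(S))$ is zero. Here we use that matrix coefficients of
unitary representations decay, and that a highest weight module has no
cohomology in low degree unless its weight is almost dominant.

The outcome is local rigidity in $\Diff(S)$ under exactly the hypotheses of
Weil and Garland--Raghunathan (Theorem \ref{thm:main}).

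\medskip
\noindent{\bf Organization of the paper.}
Section 2 reviews earlier results. Section 3 fixes the norms and states the
main theorem with two corollaries. Section 4 is devoted to infinitesimal
rigidity and to the homotopy operators. In Section 5 we state an abstract
rigidity theorem and deduce our results from it. Appendix 1 proves the
abstract theorem. Appendix 2 contains one lemma of hyperbolic geometry and one
of Lie algebra cohomology.

\section{Rigidity by hyperbolicity}

We recall three theorems for comparison. None of them is used below.

\begin{thm}[Sullivan \cite{Sullivan}]
For a cocompact lattice of real hyperbolic space, every action on $S$ which is
$C^1$-close to the standard one is conjugate to it by a homeomorphism.
\end{thm}

Bowden and Mann \cite{BM} obtained a semiconjugacy for $C^0$-small
perturbations, for all closed manifolds of negative curvature.

\begin{thm}[Ghys \cite{Ghys}]
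For a cocompact Fuchsian group, every smooth action on the circle close to the
standard one is smoothly conjugate to an action by M\"obius transformations.
\end{thm}

\begin{thm}[Katok--Spatzier \cite{KS}]
Let $\Gamma$ be an irreducible cocompact lattice in a connected semisimple Lie
group $G$ with finite centre, no compact factor and real rank at least two.
For every parabolic subgroup $P$, the action of $\Gamma$ on $G/P$ is smoothly
locally rigid.
\end{thm}

The works closest to ours are those of Yue \cite{Yue}, on the smooth rigidity
of boundary actions in rank one, and of Asaoka \cite{Asaoka}, on the related
action of a solvable subgroup on a compact quotient of $SO(n,1)$. In view of
these, we claim no priority for cocompact real hyperbolic lattices. To our
knowledge Theorem \ref{thm:main} is new for cocompact lattices in the other
three families, and for all non-cocompact lattices.

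On the infinitesimal side, Kononenko \cite{Kononenko} proved vanishing
theorems in higher rank, and Bunke and Olbrich \cite{BO} studied the
cohomology of cocompact lattices with coefficients in smooth representations.
The passage from cohomological estimates to local rigidity of discrete group
actions appears in \cite{Fisher2} and \cite{DK}.

\section{Rigidity of boundary actions in rank one}

\subsection{Norms on the space of actions}

From now on $\HH$ is a rank one symmetric space of noncompact type and of
dimension $d+1\ge3$, scaled so that its largest sectional curvature is $-1$.
We fix a lattice $\Gamma\subset\Isom(\HH)$ and write $\rho_0$ for its action
on $S$. A base point $o$ identifies $S$ with the unit sphere of $T_o\HH$,
which we give the round metric.

For a section $v$ of a vector bundle over $S$, with a fixed metric and
connection, put
\[
\|v\|_k=\sum_{j\le k}\sup_S|\nabla^jv|,
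\]
where $|\cdot|$ is the operator norm on multilinear maps. The norm of a finite
family of sections is the maximum of their norms. If $v$ is a vector field,
$\exp v$ is the map $x\mapsto\exp_xv(x)$.

The group $\Gamma$ is finitely presented. We fix a finite generating set
$\Sigma$, large enough for Lemma \ref{lem:paths}. An action $\rho$ near
$\rho_0$ is described by the vector fields $c_\rho(s)$ defined by
\begin{equation}\label{eq:crho}
\rho(s)=\exp\big(c_\rho(s)\big)\circ\rho_0(s),\qquad s\in\Sigma .
\end{equation}
The notion of $C^l$-closeness given by $\|c_\rho\|_l$ does not depend on
$\Sigma$.

\subsection{The results}

Our hypothesis is
\begin{equation}\tag{$*$}
\dim\HH\ge4,\qquad\text{or}\qquad \dim\HH=3\text{ and $\Gamma$ is cocompact.}
\end{equation}

\begin{thm}\label{thm:main}
Assume $(*)$. There are an integer $l$ and constants $\beta,C>0$ with the
following property. If $\rho:\Gamma\to\Diff^\infty(S)$ is a homomorphism with
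$\|c_\rho\|_l\le\beta$, then there is a $C^\infty$ diffeomorphism
$\psi=\exp v$ of $S$ such that
\[
\psi^{-1}\circ\rho(\gamma)\circ\psi=\rho_0(\gamma)\quad(\gamma\in\Gamma),
\qquad\|v\|_1\le C\|c_\rho\|_l .
\]
\end{thm}

\begin{rem}
Hypothesis $(*)$ cannot be dropped. Teichm\"uller deformations in dimension
two, and Thurston's deformations of cusped manifolds in dimension three,
change the multipliers at fixed points, so they are not smooth conjugations.
\end{rem}

\begin{rem}
The integer $l$ given by the proof depends on $\Gamma$. We do not prove that
$C^1$-closeness is enough.
\end{rem}

\begin{cor}\label{cor:analytic}
If the action $\rho$ in Theorem \ref{thm:main} is real analytic, so is $\psi$.
\end{cor}

\begin{cor}\label{cor:foliation}
Let $\Gamma\backslash\HH$ be a closed manifold of dimension at least three.
Every smooth foliation of its unit tangent bundle which is sufficiently
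$C^\infty$-close to the weak stable foliation of the geodesic flow is
diffeomorphic to that foliation.
\end{cor}

\section{Infinitesimal rigidity of boundary actions}

The aim of this section is to prove the following theorem and to make it
quantitative.

\begin{thm}\label{thm:H1}
Under $(*)$, we have $H^1(\Gamma,\Vect(S))=0$, where $\Vect(S)$ is the space
of $C^\infty$ vector fields.
\end{thm}

\subsection{The complex associated to a presentation}

Let $V$ be the space of smooth sections of a $\Gamma$-equivariant vector
bundle over $S$. A map $c:\Sigma\to V$ extends to the free group on $\Sigma$
by the rule
\[
c(ww')=c(w)+w\cdot c(w').
\]
Let $R$ be a finite set of relators which presents $\Gamma$. Adding further
relators does no harm. The complex
\[
V\xrightarrow{\ \delta_0\ }V^\Sigma\xrightarrow{\ \delta_1\ }V^R,\qquad
(\delta_0u)(s)=s\cdot u-u,\qquad(\delta_1c)(r)=c(r),
\]
computes $H^1(\Gamma,V)$. Call an operator between these spaces
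\emph{elementary} if its matrix entries are finite sums of terms
\begin{equation}\label{eq:term}
u\longmapsto\varphi\,(\gamma\cdot u),\qquad
\varphi\in C^\infty(S),\ \gamma\in\Gamma .
\end{equation}
Elementary operators are bounded for every norm $\|\cdot\|_k$.

\subsection{Estimates for the homotopy operators}

Let $\angle$ denote the angle seen from $o$. For $x\in S$ put
\[
\Gamma_x(\tau,\eps)=\{\gamma\in\Gamma:\ \dist(o,\gamma o)>\tau,\
\angle(\gamma o,x)>\eps\}.
\]
For fixed $\gamma$, membership is an open condition on $x$. The Cayley graph
of $\Gamma$ has edges from $\gamma$ to $\gamma s$, $s\in\Sigma$. The next
lemma is proved in Appendix 2.

\begin{lem}\label{lem:paths}
If $\Sigma$ is large enough, the following hold for all $\eps\in(0,\pi/2)$.
\begin{enumerate}
\item[(a)] There is $\tau$ such that $\|D\gamma^{-1}(x)\|\le1/2$ for all
$x\in S$ and $\gamma\in\Gamma_x(\tau,\eps)$.
\item[(b)] For every $\tau$ there is $\tau'$ such that, for all $x\in S$, any
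two elements of $\Gamma_x(\tau',\eps)$ are joined by an edge path with all its
vertices in $\Gamma_x(\tau,\eps/2)$.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:T}
For a suitable $R$ there are elementary operators $h_0,h_1,T$ with
\begin{equation}\label{eq:homotopy}
1-T=\delta_0h_0+h_1\delta_1\qquad\text{on }V^\Sigma,
\end{equation}
such that every term \eqref{eq:term} of $T$ satisfies
$\|D\gamma^{-1}\|\le1/2$ on $\supp\varphi$.
\end{prop}

\begin{proof}
Each $s\in\Sigma$ is a homeomorphism of the closed ball $\HH\cup S$. By
compactness there is $\eps\in(0,\pi/2)$ such that for every $\tau'$ there is
$\tau''\ge\tau'$ with
\[
s\,\Gamma_{s^{-1}x}(\tau'',\pi/2)\subset\Gamma_x(\tau',\eps)
\qquad(x\in S,\ s\in\Sigma).
\]
Choose $\tau$ by Lemma \ref{lem:paths}(a) applied to $\eps/2$, then $\tau'$ by
part (b), then $\tau''$.

The orbit $\Gamma o$ accumulates at every point of $S$. So there are a finite
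partition of unity $(\chi_i)$ and elements $g_i$ such that
$g_i\in\Gamma_x(\tau'',\pi/2)$ for all $x\in\supp\chi_i$. Let $w_i$ be a word
representing $g_i$, and set
\[
h_0c=-\sum_i\chi_i\,c(w_i).
\]
The functions $\chi_{ijs}=\chi_i\,(\chi_j\circ s^{-1})$ have sum $1$ for each
$s$. Hence
\begin{equation}\label{eq:defect}
(c-\delta_0h_0c)(s)=\sum_{i,j}\chi_{ijs}\big(c(sw_j)-c(w_i)\big).
\end{equation}

If $x\in\supp\chi_{ijs}$, both $g_i$ and $sg_j$ lie in $\Gamma_x(\tau',\eps)$.
They are joined by a path in $\Gamma_x(\tau,\eps/2)$, and the same path works
for all points near $x$. We can therefore write $\chi_{ijs}$ as a finite sum
of functions $\varphi$, each with a word $y$, so that $g_iy=sg_j$ in $\Gamma$
and $\|D\gamma^{-1}\|\le1/2$ on $\supp\varphi$ for every vertex $\gamma$ of the
path which starts at $g_i$ and reads $y$.

The word $r=w_iy(sw_j)^{-1}$ is a relator, and we add it to $R$. From
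$c(r)+c(sw_j)=c(w_i)+g_i\cdot c(y)$ we get
\[
\varphi\big(c(sw_j)-c(w_i)\big)
=\varphi\,\big(g_i\cdot c(y)\big)-\varphi\,(\delta_1c)(r).
\]
Insert this in \eqref{eq:defect}. The first terms define $T$ and the second
terms define $h_1$. Finally, $g_i\cdot c(y)$ is a sum of terms
$\pm\gamma\cdot c(s')$ with $\gamma$ a vertex of the path.
\end{proof}

\begin{prop}\label{prop:h}
The space $\delta_0V$ is closed and of finite codimension in $\ker\delta_1$.
If $H^1(\Gamma,V)=0$, there are $k_0\ge2$ and a linear map $h:V^\Sigma\to V$
such that
\begin{equation}\label{eq:h}
\|hc\|_k\le C_k\|c\|_k\quad(k\ge k_0),\qquad
\|c-\delta_0hc\|_{k_0}\le C\|\delta_1c\|_{k_0}.
\end{equation}
\end{prop}

\begin{proof}
Let $B_k$ be the Banach space of $1$-cochains of class $C^k$. Differentiate a
term of $T$ $k$ times. The only contribution containing $\nabla^kc$ carries $k$
factors $D\gamma^{-1}$. Therefore
\[
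\|Tc\|_k\le C\,2^{-k}\|c\|_k+C_k\|c\|_{k-1},
\]
with $C$ independent of $k$. Choose $k_0\ge2$ with $C2^{-k_0}\le1/2$. The
inclusion $B_k\subset B_{k-1}$ is compact. By Hennion's theorem \cite{Hennion},
this inequality implies that $T$ has essential spectral radius at most $1/2$
on $B_k$, for every $k\ge k_0$. Outside the closed disc of radius $1/2$ its
spectrum thus consists of isolated eigenvalues of finite multiplicity.

On $B_{k_0}$, let $\Pi$ be the spectral projector of $T$ at $1$, which has
finite rank. Let $Q$ be the inverse of $1-T$ on $\ker\Pi$, extended by zero on
$\im\Pi$. Then
\[
Q(1-T)=(1-T)Q=1-\Pi .
\]
Both $\Pi$ and $Q$ are contour integrals of the resolvent around $1$, so they
restrict to bounded operators on every $B_k$, $k\ge k_0$. As $B_k$ is dense in
$B_{k_0}$, we have $\im\Pi=\Pi B_k$. Hence $\im\Pi$ consists of smooth
cochains.

By \eqref{eq:homotopy}, $T$ preserves the closed subspace
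$Z=\ker\delta_1\subset B_{k_0}$. The resolvent preserves $Z$ near infinity,
hence near $1$ by analytic continuation. So $\Pi$ and $Q$ preserve $Z$, and
\begin{equation}\label{eq:Z}
c=\Pi c+\delta_0h_0Qc\qquad(c\in Z).
\end{equation}
A smooth cocycle $c$ is therefore a coboundary exactly when $\Pi c$ belongs to
the finite-dimensional space $\im\Pi\cap\delta_0V$. This proves the first
assertion.

Suppose that $H^1(\Gamma,V)=0$. Choose a linear map $\sigma:\im\Pi\to V$ with
$\delta_0\sigma=1$ on $Z\cap\im\Pi$, and put $h=h_0Q+\sigma\Pi$. The first
estimate in \eqref{eq:h} holds, and $e=1-\delta_0h$ vanishes on $Z$ by
\eqref{eq:Z}. For an arbitrary cochain $c$, formula \eqref{eq:homotopy} gives
\[
c-Qh_1\delta_1c-\Pi c=Q\delta_0h_0c\in Z .
\]
Applying $\delta_1$, we get $\|\delta_1\Pi c\|_{k_0}\le C\|\delta_1c\|_{k_0}$.
Applying $e$, we get $ec=eQh_1\delta_1c+e\Pi c$. On the finite-dimensional
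space $\im\Pi$ the kernel of $\delta_1$ is contained in that of $e$, so
$\|e\Pi c\|_{k_0}\le C\|\delta_1\Pi c\|_{k_0}$. The second estimate follows.
\end{proof}

\subsection{The Chevalley--Eilenberg complex of the parabolic subgroup}

Let $G$ be the identity component of $\Isom(\HH)$, let $K$ be the stabilizer
of $o$, and write $S=G/P$ with $P=MAN$. The group $M$ is connected because
$d\ge2$. All Lie algebras and modules will be complexified. We have
\[
\fg=\bar\fn_2\oplus\bar\fn_1\oplus\fl\oplus\fn_1\oplus\fn_2,\qquad
\fl=\fm\oplus\fa,\qquad\fn=\fn_1\oplus\fn_2,\qquad\dim\fn=d .
\]
Here a generator $X$ of $\fa$ acts by $j$ on $\fn_j$ and by $-j$ on
$\bar\fn_j$, and $\fn_2=0$ in the real hyperbolic case. Put $a_t=\exp tX$.

Fix a Cartan subalgebra of $\fl$ and a system of positive roots of $\fg$ which
contains the roots of $\bar\fn$. Category $\cO$ and highest weights refer to
this choice. In particular $\fn$ is spanned by \emph{negative} root vectors.
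Let $\varrho$ be half the sum of the positive roots and $W$ the Weyl group.

The $P$-module $\fg/\fp$ has a filtration whose quotients are the irreducible
$\fl$-summands of $\bar\fn_1$ and $\bar\fn_2$, with $N$ acting trivially. Fix
such a summand $E\subset\bar\fn_w$, where $w\in\{1,2\}$, and let $\theta$ be
its highest weight. For the rest of this section,
\[
V=\{f\in C^\infty(G,E):\ f(gp)=p^{-1}f(g)\text{ for }p\in P\}.
\]

Suppose that $\Gamma\subset G$ is torsion free. Then $H^1(\Gamma,V)$ is the
cohomology of the $\Gamma$-invariant $V$-valued forms on $\HH$. A closed form
$\omega$ corresponds to the cocycle $\gamma\mapsto\int_o^{\gamma o}\omega$.
Since $G/M=\HH\times S$, the formula
\begin{equation}\label{eq:dictionary}
c(Y)(g)=\omega_{go}(g_*Y)(g),\qquad Y\in\fp,\ g\in G,
\end{equation}
and its analogues in other degrees identify these forms with the relative
Chevalley--Eilenberg complex
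$C^\bullet(\fp,M;C^\infty(\Gamma\backslash G)\otimes E)$.

We will use the theorem of Casselman and Osborne \cite{CO} in the following
form. Let $L$ be any $\fg$-module. On an irreducible finite-dimensional
$\fl$-submodule of $H^j(\fn,L)$ with lowest weight $-\eta$, the centre of
$U(\fg)$ acts by the character with Harish-Chandra parameter $-\eta-\varrho$.

The algebraic input is the next lemma, proved in Appendix 2.

\begin{lem}\label{lem:alg}
Let $d\ge3$, and let $L\in\cO$ be locally finite under $\fl$.
\begin{enumerate}
\item[(a)] If $L$ is simple and $E^*$ occurs in $H^1(\fn,L)$, then $X$ has a
real eigenvalue $\le0$ on $L$.
\item[(b)] If $L$ has infinitesimal character $\theta+\varrho$, then
$H^1(\fn,L)$ is finite-dimensional and all eigenvalues of $X$ on it are real
and $\ge0$.
\end{enumerate}
\end{lem}

\subsection{Vanishing for unitary coefficients}

We need three classical facts about a nontrivial irreducible unitary
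representation $\pi$ of $G$, with smooth vectors $\pi^\infty$ and $K$-finite
vectors $\pi_K$.
\begin{enumerate}
\item[(i)] Its matrix coefficients tend to zero at infinity \cite{HM}.
\item[(ii)] The inclusion $\pi_K\subset\pi^\infty$ induces an isomorphism of
the finite-dimensional $\fl$-modules $H_j(\fn,\cdot)$ for all $j$. This is
Casselman's comparison theorem \cite{HT,BO}.
\item[(iii)] Let $J(\pi)$ be the Jacquet module, spanned by the generalized
eigenvectors of $X$ in $\varprojlim\pi_K/\fn^k\pi_K$. It is a $\fg$-module of
finite length, its composition factors lie in $\cO$ and are locally finite
under $\fl$, and $H_j(\fn,J(\pi))\cong H_j(\fn,\pi_K)$ as $\fl$-modules
\cite[\S2]{HS}, \cite[Ch.~4]{Wallach}.
\end{enumerate}
By Poincar\'e duality for $\fn$, (ii) and (iii) also hold for cohomology.

\begin{prop}\label{prop:unitary}
Let $d\ge2$ and let $\cH$ be a separable unitary representation of $G$. Every
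$1$-cocycle of $C^\bullet(\fp,M;\cH^\infty\otimes E)$ is a limit of
coboundaries in the topology of $\cH^\infty$.
\end{prop}

\begin{proof}
Let $c$ be a cocycle. The class of $c|_\fn$ is invariant under $\fl$, so it
defines an $\fl$-homomorphism
\[
[c]:E^*\longrightarrow H^1(\fn,\cH^\infty).
\]
If $[c]=0$, then $c$ is a coboundary. Indeed, after subtracting the coboundary
of an $M$-invariant primitive we have $c|_\fn=0$. Then $c(X)$ is fixed by $N$,
so it lies in $\cH^G\otimes E$ by the Howe--Moore theorem. On this space $X$
acts by $-w$, and $c$ is the coboundary of $-c(X)/w$.

Let $\chi$ be the character with parameter $-\theta-\varrho$. The centre of
$U(\fg)$ acts by $\chi$ on the image of $[c]$.

\smallskip
\emph{Step 1: if $\cH=\pi$ is irreducible, then $[c]=0$.}
For trivial $\pi$ this holds because $X$ is negative on $\fn^*$ and positive
on $E^*$.

Suppose that $d=2$, so that $\fg=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. The
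Casimir elements of the two factors act on $\pi$ by complex conjugate scalars.
But $\theta$ is a root of one factor, so $\chi$ vanishes on exactly one of
them. Thus $\pi$ does not have infinitesimal character $\chi$, and $[c]=0$.

Let $d\ge3$ and let $\pi$ be nontrivial. We check the known fact that each
eigenvalue $\kappa$ of $X$ on $\pi^\infty/\fn\pi^\infty$ has positive real
part. Take a continuous $P$-map $\ell$ from $\pi^\infty$ onto an irreducible
$MA$-module on which $X$ acts by $\kappa$. Take $\Phi\in C_c^\infty(P\bar N)$
which is, for the product measure, the product of an approximate identity on
$P$ and a function $\phi$ of integral one on $\bar N$. For an invertible
matrix $B$ and all $v\in\pi^\infty$ we get, as $t\to-\infty$,
\begin{align*}
\ell\big(\pi(\Phi)\pi(a_t)v\big)
&=e^{\kappa t}B\int_{\bar N}\phi(\bar n)\,
\ell\big(\pi(a_{-t}\bar na_t)v\big)\,d\bar n\\
&=e^{\kappa t}\big(B\ell(v)+o(1)\big).
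\end{align*}
The components of the left side are matrix coefficients, so they tend to zero
by (i). Hence $\operatorname{Re}\kappa>0$.

Since $\fn$ raises the eigenvalues of $X$, all its eigenvalues on $J(\pi)$
have positive real part. By Lemma \ref{lem:alg}(a), $E^*$ does not occur in
$H^1(\fn,L)$ for any composition factor $L$ of $J(\pi)$. By the long exact
sequences it does not occur in $H^1(\fn,J(\pi))\cong H^1(\fn,\pi^\infty)$.

\smallskip
\emph{Step 2: the general case.}
Let $z_1,\dots,z_m$ generate the ideal $\ker\chi$ of the centre, and put
$\Theta=\sum z_i^*z_i\in\ker\chi$. Write $\cH$ as a direct integral of
irreducible representations. On each of them $\Theta$ is a scalar $\ge0$,
which vanishes exactly when the infinitesimal character is $\chi$. Let $\cH_0$
and $\cH_\eps$ be the parts where $\Theta=0$ and $\Theta\ge\eps$. Let $c_0$
and $c_\eps$ be the projections of $c$. They are cocycles, and
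$c_0+c_\eps\to c$ in $\cH^\infty$ as $\eps\to0$.

On $\cH_\eps$ the inverse of $\Theta$ is bounded and commutes with $G$. So
$\Theta^{-1}c_\eps$ is a cocycle and $[c_\eps]=\Theta[\Theta^{-1}c_\eps]=0$.
Thus $c_\eps$ is a coboundary.

Only finitely many irreducible representations have infinitesimal character
$\chi$. Hence $\cH_0$ is a Hilbert sum of irreducible representations, and
$c_0$ is a limit of coboundaries by Step 1.
\end{proof}

\subsection{The cusps}

To apply Proposition \ref{prop:unitary} we need square integrable
representatives, as in the classical argument of \cite{GR}.

\begin{lem}\label{lem:cusp}
Let $d\ge3$ and let $\Lambda$ be a lattice in $N$. Every class in
$H^1(\Lambda,V)$ is represented by a closed $N$-invariant $V$-valued form on
$\HH$ with the following property. Its cochain \eqref{eq:dictionary}, and each
left invariant derivative of this cochain, grows at most polynomially in $t$
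on $Na_tK$ as $t\to+\infty$.
\end{lem}

\begin{proof}
Let $V_0\subset V$ consist of the sections which vanish to infinite order at
$eP$. By Borel's lemma $\hat J=V/V_0$ is the space of Taylor series at $eP$.
Restriction to the open $N$-orbit identifies $V_0$ with the Schwartz space
$\mathcal S(N,E)$, on which $N$ acts by left translations.

If $Z$ is a Fr\'echet space with trivial action,
$C^\bullet(\fn,\mathcal S(N,Z))$ is the de Rham complex of $\R^d$ with
$Z$-valued Schwartz coefficients. It is exact in degrees less than $d$. Hence
\[
H^1(\fn,V_0)=H^2(\fn,V_0)=0 .
\]
Also $H^1(\Lambda,V_0)=H^1(\fn,C^\infty(\Lambda\backslash N,V_0))$. The
substitution $f(y,x)\mapsto f(yx^{-1},x)$, where $y\in\Lambda\backslash N$ and
$x\in N$, turns the last module into $\mathcal S(N,Z)$ with
$Z=C^\infty(\Lambda\backslash N,E)$. So $H^1(\Lambda,V_0)=0$. We conclude that
\[
H^1(\fn,V)\cong H^1(\fn,\hat J),\qquad
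H^1(\Lambda,V)\hookrightarrow H^1(\Lambda,\hat J).
\]
The module $\hat J$ is an inverse limit of finite-dimensional unipotent
$N$-modules. By Malcev's theorem \cite[Ch.~II]{Rag}, a cocycle of $\Lambda$
with values in such a module extends uniquely to $N$. By uniqueness the
extensions are compatible, so $H^1(\fn,\hat J)\to H^1(\Lambda,\hat J)$ is onto.
It follows that $H^1(\fn,V)\to H^1(\Lambda,V)$ is onto.

The space $\hat J$ is the product of the finite-dimensional eigenspaces of
$X$. Their direct sum is the dual in $\cO$ of the parabolic Verma module with
highest weight $\theta$. By Lemma \ref{lem:alg}(b), $H^1(\fn,V)$ is
finite-dimensional and the eigenvalues of $X$ on it are $\ge0$.

Choose a space $\mathcal Z$ of cocycles $\fn\to V$ which maps isomorphically
onto $H^1(\fn,V)$. Let $\partial$ be the differential of $C^\bullet(\fn,V)$.
There are linear maps $D:\mathcal Z\to\mathcal Z$ and $b:\mathcal Z\to V$ with
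\[
X\cdot c=Dc+\partial b(c)\qquad(c\in\mathcal Z),
\]
and the eigenvalues of $D$ are $\ge0$. Given $c\in\mathcal Z$, put
$c_t=e^{-tD}c$. Define a form on $\HH=NA\,o$ by setting, at $g=na_t$,
\[
\omega(g_*Y)=g\cdot c_t(Y)\quad(Y\in\fn),\qquad
\omega(g_*X)=g\cdot b(c_t).
\]
It is $N$-invariant. It is closed because $\partial c_t=0$ and
$\frac{d}{dt}c_t+X\cdot c_t=\partial b(c_t)$. Its restriction to $No$ is given
by $c$, so it represents the image of $c$ in $H^1(\Lambda,V)$.

At $na_tk$, the cochain \eqref{eq:dictionary} is a linear combination of the
values at $k$ of $b(c_t)$ and of the $c_t(Y)$, with coefficients smooth in
$k$. On left $N$-invariant functions, left invariant vector fields are
combinations of $\partial_t$ and of derivatives in $k$, again with
coefficients smooth in $k$. Since $e^{-tD}$ grows at most polynomially, the
lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:H1}}

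Restriction to a subgroup of finite index is injective on $H^1$. So we may
assume that $\Gamma$ is a neat subgroup of $G$ \cite[Ch.~VI]{Rag}. It is then
torsion free. The quotient $\Gamma\backslash\HH$ is the union of a compact set
and finitely many cusps \cite{GR}, and each cusp group is a lattice in a
conjugate of $N$. By the filtration of $\fg/\fp$, it is enough to prove that
$H^1(\Gamma,V)=0$ for each $E$.

Represent a class by a closed invariant form $\omega$. If there are cusps,
then $d\ge3$ by $(*)$. On each cusp, $\omega$ differs from a form given by
Lemma \ref{lem:cusp} by the differential of an invariant function. Cut these
functions off and subtract their differentials from $\omega$. The cochain $c$
of the new form, and all its left invariant derivatives, grow at most
polynomially in the depth $t$. The volume of the cross-sections of a cusp
decays exponentially in $t$. Thus $c$ takes its values in
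$L^2(\Gamma\backslash G)^\infty\otimes E$.

By Proposition \ref{prop:unitary} and the Sobolev inequalities, $\omega$ is a
limit of differentials of invariant functions, in $C^\infty$ on compact
subsets of $\HH\times S$. So the cocycle $\gamma\mapsto\int_o^{\gamma o}\omega$
is a limit of coboundaries. By the first assertion of Proposition
\ref{prop:h}, it is a coboundary. \qed

\section{Proof of the main theorems}

\subsection{Idea of the proof}

Let $\rho$ be close to $\rho_0$ and put $c=c_\rho$. Because $\rho$ satisfies
the relations of $\Gamma$, the cochain $\delta_1c$ is quadratic in $c$.
Conjugating $\rho$ by $\exp(-hc)$ replaces $c$ by $c-\delta_0hc$, up to
another quadratic term. By \eqref{eq:h}, the new error is quadratic, and we
repeat. This is the scheme of \cite[\S6]{MMZ}. The quadratic terms lose one
derivative, but $h$ loses none. For this reason interpolation is enough here,
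and the smoothing operators of \cite{MMZ} are not needed.

\subsection{An abstract rigidity theorem}

\begin{thm}\label{thm:abstract}
Let $\rho_0$ be a smooth action of a finitely presented group
$\langle\Sigma\mid R\rangle$ on a closed Riemannian manifold, and let $V$ be
the space of smooth vector fields. Suppose that there are $k_0\ge2$ and a
linear map $h:V^\Sigma\to V$ satisfying \eqref{eq:h}. Then there are
$\beta,C>0$ such that every smooth action $\rho$ with
\[
\|c_\rho\|_{k_0+2}\le1\qquad\text{and}\qquad\|c_\rho\|_{k_0}\le\beta
\]
satisfies $\psi^{-1}\rho\,\psi=\rho_0$ for a $C^\infty$ diffeomorphism
$\psi=\exp v$ with $\|v\|_1\le C\|c_\rho\|_{k_0}$.
\end{thm}

The proof is given in Appendix 1.

\subsection{Proof of Theorem \ref{thm:main}}

Theorem \ref{thm:H1} and Proposition \ref{prop:h}, applied to the tangent
bundle of $S$, provide the operator $h$. Theorem \ref{thm:abstract} then gives
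the result with $l=k_0+2$. \qed

\subsection{Proof of Corollaries \ref{cor:analytic} and \ref{cor:foliation}}

Let $\rho$ be analytic and let $\gamma\in\Gamma$ be loxodromic. Near the
attracting fixed point of $\rho_0(\gamma)$, the map $\psi$ is a smooth
conjugacy between two analytic contractions. By the Poincar\'e--Dulac theorem,
both contractions have polynomial normal forms in analytic coordinates. A
smooth conjugacy between such normal forms is polynomial. So $\psi$ is
analytic near that point, and by equivariance on its basin, which is $S$ minus
one point. Using $\gamma^{-1}$ covers the remaining point.

For the second corollary, the unit tangent bundle is
$\Gamma\backslash(\HH\times S)$, and the weak stable foliation is the
suspension of $\rho_0$. A nearby foliation is still transverse to the compact
fibres. It is therefore the suspension of its holonomy action, which is close
to $\rho_0$. Theorem \ref{thm:main} conjugates the two holonomies, and
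conjugate actions have diffeomorphic suspensions. \qed

\section{Appendix 1: Proof of Theorem \ref{thm:abstract}}

We use the standard estimates for compositions; see \cite[Part II]{Hamilton}
and \cite[Appendix 2]{MMZ}. Let $f$ be a fixed diffeomorphism, let $v,v'$ be
small in $C^1$, and let $k\ge1$. Then
\begin{gather*}
\exp v\circ\exp v'=\exp(v+v'+q_1),\qquad(\exp v)^{-1}=\exp(-v+q_2),\\
f\circ\exp v\circ f^{-1}=\exp(f_*v+q_3),
\end{gather*}
where
\begin{align}
\|q_1\|_k&\le C_k(\|v\|_k+\|v'\|_k),&
\|q_2\|_k+\|q_3\|_k&\le C_k\|v\|_k,\label{eq:lin}\\
\|q_1\|_k&\le C_k(\|v\|_{k+1}\|v'\|_1+\|v\|_1\|v'\|_{k+1}),&
\|q_2\|_k+\|q_3\|_k&\le C_k\|v\|_1\|v\|_{k+1}.\label{eq:quad}
\end{align}

\emph{One step.} Let $c=c_\rho$ be small in $C^{k_0}$. Expanding
$\rho(r)=\mathrm{id}$ for $r\in R$ with \eqref{eq:lin} and \eqref{eq:quad}, we
find
\[
\|\delta_1c\|_{k_0}\le C\|c\|_1\|c\|_{k_0+1}.
\]
Put $u=-hc$ and $\rho'=(\exp u)^{-1}\rho\,\exp u$, and let $c'=c_{\rho'}$. The
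same estimates and \eqref{eq:h} give $c'=c+\delta_0u+q$ with
$\|q\|_{k_0}\le C\|c\|_{k_0}\|c\|_{k_0+1}$. By \eqref{eq:h} again and by
interpolation,
\begin{equation}\label{eq:low}
\|c'\|_{k_0}\le C\|c\|_{k_0}\|c\|_{k_0+1}
\le C\|c\|_{k_0}^{3/2}\|c\|_{k_0+2}^{1/2}.
\end{equation}
On the other hand \eqref{eq:lin} and \eqref{eq:h} give
\begin{equation}\label{eq:high}
\|c'\|_k\le C_k\|c\|_k\qquad(k\ge k_0).
\end{equation}

\emph{The iteration.} Starting from $c_0=c_\rho$, repeat this step to obtain
cochains $c_n$ and vector fields $u_n=-hc_n$. Put $\eps_n=\|c_n\|_{k_0}$. By
\eqref{eq:high} we have $\|c_n\|_k\le C_k^n\|c_0\|_k$. Since
$\|c_0\|_{k_0+2}\le1$, inequality \eqref{eq:low} gives a constant $A>1$ with
\[
\eps_{n+1}\le A^{n+1}\eps_n^{3/2}.
\]
The numbers $y_n=A^{2n+6}\eps_n$ satisfy $y_{n+1}\le y_n^{3/2}$. So, if
$\beta$ is small, every step is defined and
\[
\eps_n\le(A^6\eps_0)^{(3/2)^n}.
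\]
The inequality $\|c_n\|_k\le C_k\|c_n\|_0^{1/2}\|c_n\|_{2k}^{1/2}$ now shows
that, for each $k$, both $\|c_n\|_k$ and $\|u_n\|_k$ tend to zero faster than
any geometric sequence.

\emph{Convergence.} Define $v_0=0$ and $\exp v_{n+1}=\exp v_n\circ\exp u_n$.
As long as $v_n$ stays small in $C^1$, inequality \eqref{eq:lin} shows that
each $\|v_n\|_k$ grows at most geometrically. For $k=2$ the bound is uniform
in $\rho$. Inequality \eqref{eq:quad} gives
\[
\|v_{n+1}-v_n\|_k\le C_k(1+\|v_n\|_{k+1})\|u_n\|_{k+1}.
\]
Taking $k=1$ and summing, we get $\|v_n\|_1\le C\eps_0$. So $v_n$ does stay
small in $C^1$ if $\beta$ is small. Taking any $k$, we see that $v_n$
converges in $C^\infty$ to a field $v$, and $\psi=\exp v$ is a diffeomorphism.
The action $(\exp v_n)^{-1}\rho\,\exp v_n$ has cochain $c_n$, which tends to
zero. Hence $\psi^{-1}\rho\,\psi=\rho_0$. \qed

\section{Appendix 2: Some technical results}

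\subsection{Paths near infinity}

\begin{proof}[Proof of Lemma \ref{lem:paths}]
(a) Write $\gamma=ka_tk'$, where $t=\dist(o,\gamma o)$ and $k,k'$ are
isometries fixing $o$. The point $k^{-1}x$ is at angle more than $\eps$ from
$eP$. On $S\setminus\{eP\}\cong N$, the map $a_{-t}$ is a linear contraction
in exponential coordinates. Its derivative tends to zero uniformly on compact
sets as $t\to+\infty$.

(b) By \cite{GR} there is a locally finite $\Gamma$-invariant family of open
horoballs, with disjoint closures and not containing $o$, whose complement
$\HH_0$ is cocompact. The family is empty if $\Gamma$ is cocompact. Let every
point of $\HH_0$ be within distance $\lambda$ of $\Gamma o$. We require
$\Sigma$ to contain all $\gamma$ with $\dist(o,\gamma o)\le2\lambda+1$.

Let $B$ be a horoball of the family, with centre $p$, and put
\[
F=\{z\in\partial B:\ \dist(o,z)>\tau'\}.
\]
This set has two properties.

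First, $F$ has small angular size. If $z\in\partial B$ and $t=\dist(o,z)$,
comparison with the hyperbolic plane gives
$\cosh t-\sinh t\cos\angle(z,p)\le1$, because $o\notin B$. Thus
$\cos\angle(z,p)\ge\tanh(\tau'/2)$ on $F$. For $\tau'$ large, the angular
diameter of $F$ is less than $\eps/4$, uniformly in $B$.

Second, $F$ is path connected. After a rotation we may assume that $p=eP$ and
$\partial B=Na_{t_0}o$. By the distance formula in horospherical coordinates,
the distance from $o$ to $\exp(Y_1+Y_2)a_{t_0}o$, for real $Y_j\in\fn_j$, is an
increasing function of $(a+|Y_1|^2)^2+b|Y_2|^2$ for some $a,b>0$. So $F$ is
the complement of a compact convex set in $\R^d$, and $d\ge2$.

Now let $\gamma,\gamma'\in\Gamma_x(\tau',\eps)$. The region
$\{z:\dist(o,z)>\tau',\ \angle(z,x)>\eps\}$ is the product of a ray and a
spherical cap. Join $\gamma o$ to $\gamma'o$ inside it. The path meets
finitely many horoballs. For each of them in turn, replace the part between
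the first entry and the last exit by a path in $F$. The new path lies in
$\HH_0$, at distance more than $\tau'$ from $o$ and at angle more than
$3\eps/4$ from $x$.

Mark points on this path at successive distances at most $1$, and replace each
by a point of $\Gamma o$ within distance $\lambda$. This gives an edge path
from $\gamma$ to $\gamma'$. If $\tau'$ is large, its vertices lie in
$\Gamma_x(\tau,\eps/2)$.
\end{proof}

\subsection{Cohomology of highest weight modules}

Let $\fu^-\supset\fn$ be the sum of all negative root spaces, and let
$\nu=\dim\fu^-$. Write $x\cdot\mu=x(\mu+\varrho)-\varrho$, and let $M(\mu)$
and $L(\mu)$ be the Verma module and the simple module of highest weight
$\mu$. For an integral weight $\mu$ put
\[
m(\mu)=\#\{\alpha>0:\ \langle\mu+\varrho,\alpha^\vee\rangle\le0\}.
\]
Suppose that $\lambda$ is integral, that $\lambda+\varrho$ is dominant and
that $\mu\in W\cdot\lambda$. Then $m(\mu)$ is the length $\ell(x)$ of the
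\emph{longest} $x$ with $\mu=x\cdot\lambda$.

We use the following results; see \cite[Chapters 6 and 7]{Humphreys}.
\begin{enumerate}
\item[(1)] For $L\in\cO$, the weight space $H_k(\fu^-,L)_\mu$ is dual to
$\Ext^k_\cO(M(\mu),L^\vee)$, where $L^\vee$ is the dual of $L$ in $\cO$.
Simple modules are self-dual.
\item[(2)] The module $M(y\cdot0)$ has projective dimension at most $\ell(y)$.
Moreover $\Ext^k_\cO(M(y\cdot0),L(x\cdot0))=0$ for $k>\ell(y)-\ell(x)$
(Schmid \cite{Schmid}).
\item[(3)] The translation functor from $0$ to $\lambda$ is exact, preserves
projectives, and sends a module to a direct summand of its tensor product with
a finite-dimensional module. It sends $M(x\cdot0)$ to $M(x\cdot\lambda)$. It
sends $L(x\cdot0)$ to $L(x\cdot\lambda)$ when $x$ is the longest element
giving the weight $x\cdot\lambda$.
\end{enumerate}

\begin{lem}\label{lem:depth}
Let $L\in\cO$ be locally finite under $\fl$. Suppose that $H^j(\fn,L)$
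contains an irreducible $\fl$-module with integral lowest weight $-\eta$. Then
$m(\eta)\le j$. If $L=L(\mu)$ with $\mu$ integral, then also $m(\mu)\le j$.
\end{lem}

\begin{proof}
Consider the Hochschild--Serre spectral sequence of $\fn\subset\fu^-$. By
Kostant's theorem, the terms $H^i(\fu^-\cap\fl,H^\bullet(\fn,L))$ with $i>0$
have no weights which are antidominant for $\fl$. So $-\eta$ is a weight of
$H^j(\fu^-,L)$. By Poincar\'e duality, $\mu'=-\eta-2\varrho$ is a weight of
$H_{\nu-j}(\fu^-,L)$.

Write $\mu'=y\cdot\lambda$ with $\lambda+\varrho$ dominant and $y$ shortest.
Since $\mu'+\varrho=-(\eta+\varrho)$, we have $\ell(y)=\nu-m(\eta)$. By (2)
and (3), the projective dimension of $M(\mu')$ is at most $\ell(y)$. So (1)
gives $\nu-j\le\nu-m(\eta)$, which is the first assertion.

For the second, write $\mu=x\cdot\lambda$ with $\lambda+\varrho$ dominant and
$x$ longest. By (1), (2) and Poincar\'e duality, $H^i(\fu^-,L(x\cdot0))=0$ for
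$i<\ell(x)=m(\mu)$. A finite-dimensional module has a $\fu^-$-stable
filtration with trivial quotients. So the same vanishing holds after tensoring
with it, and by (3) it holds for $L(\mu)$. Hence $j\ge m(\mu)$.
\end{proof}

Define the \emph{level} of a weight by $\lv(\mu)=-\mu(X)$. Simple roots have
level $0$ or $1$, and $\lv(\theta)=w$.

\begin{lem}\label{lem:table}
Let $d\ge3$, and let $\theta$ be the highest weight of an irreducible summand
of $\bar\fn_w$. If $\mu\in W\cdot\theta$ and $m(\mu)\le1$, then
$\lv(\mu)\ge0$.
\end{lem}

\begin{proof}
The weight $\theta$ is dominant for $\fl$, so only its pairings with the
simple roots $\alpha$ of level $1$ can be negative. In Bourbaki's notation
they are as follows.
\[
\begin{array}{l|l|l|l|l}
\text{real form}&\alpha&w&\theta&\langle\theta,\alpha^\vee\rangle\\\hline
\mathfrak{so}(d+1,1)&e_1-e_2&1&e_1+e_2&0\\\hline
\mathfrak{su}(n,1)&e_1-e_2,\ e_n-e_{n+1}&2&e_1-e_{n+1}&1,\ 1\\
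&&1&e_1-e_n&>0,\ -1\\
&&1&e_2-e_{n+1}&-1,\ >0\\\hline
\mathfrak{sp}(n,1)&e_2-e_3&2&2e_1&0\\
&&1&e_1+e_3&-1\\\hline
\mathfrak f_{4(-20)}&\alpha_4&2&2\alpha_1+3\alpha_2+4\alpha_3+2\alpha_4&0\\
&&1&\alpha_1+2\alpha_2+3\alpha_3+\alpha_4&-1
\end{array}
\]
In all cases $\theta+\varrho$ is dominant. If some pairing is $-1$, then
$\theta+\varrho$ is singular, and $m(\mu)\le1$ forces $\mu=\theta$.

In the other cases $\theta$ is dominant and
$\langle\theta,\alpha^\vee\rangle\le w-1$ for the simple roots of level $1$.
Now $m(\mu)\le1$ means that $\mu=\theta$, or that
\[
\mu=\theta-(\langle\theta,\alpha^\vee\rangle+1)\alpha
\]
for a simple root $\alpha$. The level of $\mu$ is $w$ if $\lv(\alpha)=0$, and
it is $w-\langle\theta,\alpha^\vee\rangle-1\ge0$ if $\lv(\alpha)=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:alg}]
Let $w_0$ be the longest element of $W$ and put $\theta^*=-w_0\theta$. Since
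$-X$ is conjugate to $X$, the involution $-w_0$ preserves levels. So
$\theta^*$ is also the highest weight of an irreducible summand of
$\bar\fn_w$, and Lemma \ref{lem:table} applies to it.

(a) Let $L=L(\mu)$. The lowest weight of $E^*$ is $-\theta$. By the
Casselman--Osborne theorem, $\mu+\varrho\in W(-\theta-\varrho)$, that is,
$\mu\in W\cdot\theta^*$. Lemma \ref{lem:depth} gives $m(\mu)\le1$. By Lemma
\ref{lem:table}, the eigenvalue $\mu(X)=-\lv(\mu)$ is $\le0$.

(b) Let $-\eta$ be the lowest weight of an irreducible summand of
$H^1(\fn,L)$. By the Casselman--Osborne theorem $\eta\in W\cdot\theta^*$.
There are finitely many such weights and each has finite multiplicity, so
$H^1(\fn,L)$ is finite-dimensional. Lemma \ref{lem:depth} gives $m(\eta)\le1$.
On this summand $X$ acts by $-\eta(X)=\lv(\eta)$, which is $\ge0$ by Lemma
\ref{lem:table}.
\end{proof}

\end{document}
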